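\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Semi log canonical pairs]
{Abundance for semi log canonical pairs in positive characteristic:
descent from the normalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\MO}{\mathcal O}
\newcommand{\MK}{\mathcal K}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
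\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{nasi}[thm]{}
\newcommand{\Step}[1]{\par\smallskip\noindent\textbf{Step #1.} }

\begin{document}

\begin{abstract}
We prove that the log canonical divisor of a proper semi log canonical pair
is semi-ample if its pull-back to the normalization is semi-ample.
This holds in every dimension and over every field of positive characteristic,
without assuming resolution of singularities.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The abundance conjecture for a semi log canonical (slc) pair consists of two problems.
One is abundance for its normalization, which is log canonical (lc).
The other is the descent of semi-ampleness from the normalization.
We solve the second problem in positive characteristic.

\begin{thm}\label{main}
Let $k$ be a field of characteristic $p>0$. Let $(X,\Delta)$ be an slc pair
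of any dimension, proper over a $k$-scheme $S$ of finite type,
and let $\nu:\overline X\to X$ be the normalization.
Then $K_X+\Delta$ is semi-ample over $S$ if and only if
$\nu^*(K_X+\Delta)$ is semi-ample over $S$.
\end{thm}

There is no condition on $p$ or on the Cartier index, and $k$ may be imperfect.
We assume neither the existence of log resolutions nor any part of the minimal model program.
The reduced boundary of an lc pair need not be slc, but the same statement holds for it.

\begin{thm}\label{boundary}
With $k$ and $S$ as above, let $(X,B)$ be an lc pair proper over $S$, and let $Z$ be a reduced
divisor with $Z\le\lfloor B\rfloor$. Then $(K_X+B)|_Z$ is semi-ample over $S$ if and only if
its pull-back to the normalization of $Z$ is.
\end{thm}

\begin{cor}\label{abundance}
If abundance holds for projective lc pairs of dimension $n$ over $k$, then the following hold.
\begin{enumerate}
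\item If $(X,\Delta)$ is a projective slc $n$-fold over $k$ and $K_X+\Delta$ is nef,
then $K_X+\Delta$ is semi-ample.
\item If $(X,B)$ is a projective lc $(n+1)$-fold over $k$ and $K_X+B$ is nef,
then $(K_X+B)|_{\lfloor B\rfloor}$ is semi-ample.
\end{enumerate}
\end{cor}

For $n=3$ and $k$ perfect, the hypothesis is the main theorem of the preprint \cite{BWX} when $p>42$.
For $p>3$, the preprint \cite{OAI} treats numerical dimension one, and the other cases were known
(see \cite{Xu} and the introduction of \cite{BWX}).
With these inputs, (1) holds for slc threefolds and (2) for lc fourfolds over perfect fields
of characteristic $p>3$. Theorems~\ref{main} and~\ref{boundary} do not depend on these preprints.
We do not prove any new case of abundance for lc pairs themselves.

We recall the earlier work. In characteristic zero, Fujino \cite{Fujino} proved abundance for slc
threefolds and isolated the role of pluri-canonical representations. The analogue of
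Theorem~\ref{main} is due to Fujino--Gongyo \cite{FG} and Hacon--Xu \cite{HX}.
In positive characteristic, Tanaka \cite{Tanaka} proved abundance for slc surfaces over
algebraically closed fields, and Posva \cite{Posva1} extended this to arbitrary fields.
Posva \cite{Posva2} also studied gluing for surfaces and threefolds.
Recently Qin \cite{Qin} proved abundance for slc threefolds over algebraically closed fields of
characteristic $p>42$. These proofs use the minimal model program in low dimension and
the classification of curves or surfaces.

Our plan is that of \cite{HX}, which rests on Koll\'ar's theory of sources and gluing
\cite[Chapters 4 and 5]{Kollar}. It requires two things:
\begin{enumerate}
\item[(A)] the uniqueness of the source of an lc centre;
\item[(B)] a finiteness theorem for the pluri-canonical representation of the source.
\end{enumerate}
In characteristic zero, (A) comes from the minimal model program and vanishing theorems, and (B) from
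integration or Hodge theory. Here a source is only a function field with a pluri-canonical form,
and we obtain both (A) and (B) from the fact that the Cartier operator fixes logarithmic forms.
For (B) we treat only finitely generated groups, which is enough for gluing.
The difficulty is to exclude eigenvalues that are transcendental over $\Fp$.
Given such an eigenvalue, we reglue a family over a curve by a large power of the automorphism,
and contradict a semi-positivity estimate that does not depend on the power.

Several ideas come from elsewhere. Adding the canonical divisor one copy at a time is the method of
Siu and P\u aun \cite{Paun}. Semi-positivity is deduced from the trace of Frobenius in
\cite{Patakfalvi}. Two valuations are compared through the filtration that one induces on the graded ring
of the other in \cite{BX}. The invariant in Proposition~\ref{approx} is Temkin's K\"ahler seminorm
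\cite{Temkin} (see also \cite{Canton}), and Lemma~\ref{discrete} is close to results of \cite{DS}.

\begin{nasi}[Overview of contents]
Section~1 fixes the notation for forms and valuations. Section~2 proves (A), and Section~3 proves (B).
Section~4 combines them to prove the main theorems. Section~5 contains the facts on valuations
that replace log resolutions. It depends only on Section~1.
\end{nasi}

\section{Notations}

We follow \cite{Kollar} for lc and slc pairs. Boundaries are effective $\Q$-divisors.
A {\em function field} is a finitely generated extension of $\Fp$.
The main theorems reduce to the case where $k$ is a function field (see \ref{reduction}).
Apart from that reduction, all schemes, and all rings denoted by $O$, are essentially of finite type
over $\Fp$, and differentials are taken over $\Fp$. For a variety over a function field $k$, this changes
the canonical sheaf only by a one-dimensional $k$-vector space.
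The letter $m$ denotes a positive multiple of $p-1$.

\begin{nasi}[Forms]
Let $F$ be a function field of transcendence degree $n$. Set
$\MK_F^j:=(\Omega^n_{F/\Fp})^{\otimes j}$. A {\em log form} is an element
$$\theta_f:=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}\in\MK_F^1,$$
where $f=(f_1,\dots,f_n)$ is a $p$-basis of $F$. Every $h\in F$ has a unique expression
$h=\sum_J h_J^pf^J$ with $J\in\{0,\dots,p-1\}^n$. The Cartier operator is
$$C:\MK_F^{pj+1}\to\MK_F^{j+1},\qquad C(h\theta_f^{pj+1})=h_0\theta_f^{j+1}.$$
It is additive and independent of $f$. It satisfies $C(z^ps)=zC(s)$ for forms $z$,
and it fixes every log form. For $0\ne\omega\in\MK^m_F$, set
$$\mathcal B(\omega):=\{\theta^m/\omega\mid\theta\text{ is a log form}\}\subset F^\times.$$
\end{nasi}

\begin{nasi}[Values of forms]
A $p$-basis $f$ is {\em orthogonal} for a valuation $v$ if
$v(h)=\min_Jv(h_J^pf^J)$ for all $h$. In this case we set $v(h\theta_f^j):=v(h)$.
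The derivations $D_i:=f_i\partial/\partial f_i$ satisfy $v(D_ih)\ge v(h)$, so every log form has
non-negative value. Hence the definition does not depend on the orthogonal $p$-basis. Clearly
$v(Cs)\ge v(s)/p$.

A valuation is {\em divisorial} if its value group is $\Z$ and its residue field has transcendence
degree $n-1$. These are the valuations $v_E$ of the prime divisors $E$ on normal models of $F$.
For $s\in\MK_F^j$, the value $v_E(s)$ is $j$ plus the usual order of $s$ along $E$.
Thus, if $\omega$ is a local generator of $\MO_X(m(K_X+B))\subset\MK_F^m$, then
$v_E(\omega)/m$ is the log discrepancy of $E$.

Given a homomorphism $O\to F$, a valuation is {\em over} $O$ if it is non-negative on the image of $O$.
A non-zero $\omega\in\MK_F^m$ is {\em lc over} $O$ if $u(\omega)\ge0$ for every divisorial
valuation $u$ over $O$.
\end{nasi}

\begin{nasi}[Flags]\label{flags}
A {\em flag} $v$ of length $r\ge0$ is a composite of $r$ divisorial valuations, each defined on the
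residue field of the preceding one. Its value group is $\Z^r$, ordered lexicographically,
and we write $\kappa(v)$ for its residue field.
Let the values of $f_1,\dots,f_r$ form a basis of $\Z^r$, and let $f_{r+1},\dots,f_n$ lift a $p$-basis
$\overline f$ of $\kappa(v)$. Then $f$ is an orthogonal $p$-basis. For $v(h)\ge0$, set
$$\res_v(h\theta_f^j):=\overline h\,\theta_{\overline f}^j\in\MK^j_{\kappa(v)}.$$
This is the iterated Poincar\'e residue. It is multiplicative and commutes with $C$.
It depends on $f$ only through a sign, which disappears when $m$ divides $j$.

Let $\omega$ be lc over $O$. An {\em lc flag} of $\omega$ over $O$ is a flag $v$ over $O$ with
$v(\omega)=0$. Then $\res_v\omega$ is lc over $O$ by Corollary~\ref{adjunction}.
We call $v$ {\em maximal} if $u(\res_v\omega)>0$ for every divisorial valuation $u$ of $\kappa(v)$
over $O$. Every lc flag can be continued to a maximal one.
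\end{nasi}

\begin{nasi}[\'Etale base change]\label{etale}
Let $O\to O'$ be essentially \'etale. Then $F\otimes_OO'$ is a product of finite separable extensions
of $F$. Let $u'$ be a divisorial valuation over $O'$ of one of the factors, and let $u$ be its restriction
to $F$. The ring $\MO_{u'}$ is a localization of $\MO_u\otimes_OO'$. Hence $u$ is divisorial, and
$u'(s)=u(s)$ for every form $s$ of $F$.
Conversely, let $v$ be a flag over $O$. By induction on the length, each factor of
$\kappa(v)\otimes_OO'$ is the residue field of a flag over $O'$ of the same length, which extends $v$
compatibly with values and residues of forms. We call it a {\em lift} of $v$.
Lifts of maximal lc flags are maximal.
\end{nasi}

\begin{nasi}[Forms with bounded poles]\label{Raj}
Let $X$ be a normal integral scheme with function field $F$. Let $B$ be a $\Q$-divisor with coefficients
in $[0,1]$, and $H$ an effective Weil divisor. For integers $a,j\ge0$, set
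$$R_{a,j}:=H^0(X,jK_X+\lfloor jB\rfloor+aH)\subset\MK_F^j.$$
It is defined by the inequalities $v_E(s)\ge n_j-a\mult_EH$, where $E\subset X$ is a prime divisor and
$n_j:=\lceil j(1-\mult_EB)\rceil$. We have $R_{a,j}R_{a',j'}\subset R_{a+a',j+j'}$.
Since $n_{j+1}-n_j\in\{0,1\}$, the round-up of $((p-1)n_j+n_{j+1})/p$ is $n_{j+1}$. Therefore
\begin{equation}\label{stable}
C(R_{a_1,j}\cdots R_{a_{p-1},j}\,R_{a_p,j+1})\subset R_{a,j+1}
\quad\text{if }\ \sum a_i=pa.
\end{equation}
Any finite set of forms lies in $\bigcup_jR_{1,j}$ if $H$ is large enough.
\end{nasi}

\section{Sources of lc pairs}

In this section we compare the maximal lc flags over a local ring. Their residue fields play the role
of Koll\'ar's sources. The main result is Theorem~\ref{source}.

\begin{nota}\label{local}
Let $O$ be a local ring. Let $X$ be a normal integral scheme, proper over $O$, with $H^0(X,\MO_X)=O$ and
function field $F$. Assume that $(X,B)$ is lc and that $\omega\in\MK_F^m$ generates
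$\MO_X(m(K_X+B))$. Let $v_1,v_2$ be maximal lc flags of $\omega$ over $O$.
Set $\kappa_i:=\kappa(v_i)$ and $\omega_i:=\res_{v_i}\omega$.
\end{nota}

We first pass to a cone. Take $H$ in \ref{Raj} so large that $R_{1,0}$ generates the field $F$ and
$R_{1,1}\ne0$. Embed $\MK_F^j$ in $\MK^j_{F(T)}$ by wedging each factor with $dT/T$, and set
$R_j:=\bigoplus_aR_{a,j}T^a$. The form $C(sT^a)$ equals $C(s)T^{a/p}$ if $p\mid a$, and is zero
otherwise. Thus (\ref{stable}) gives
$$\Frac R_0=F(T),\qquad R_{j+m}=\omega R_j,\qquad C(R_j^{p-1}R_{j+1})\subset R_{j+1}.$$

Take a birational morphism $X'\to X$ with $X'$ normal and projective over $O$.
Since $\MO_X(-H)^aR_{a,0}\subset\MO_X$, there is an ample effective Cartier divisor $H'$ with
$R_{a,0}\subset H^0(X',aH')$ for all $a$. Let $\widetilde O$ be the local ring of
$\bigoplus_aH^0(X',aH')T^a$ at its homogeneous maximal ideal. It is normal and contains $R_0$.

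The valuation $\ord_T$ followed by $v_i$ is a flag over $\widetilde O$, of length $r_i\ge1$.
It vanishes on $\omega$, and the residue of $\omega$ is $\omega_i$.
Let $\MO_i\supset\widetilde O$ be a chart for this flag (Lemma~\ref{chart}).
Every monomial valuation of $\MO_i$ vanishes on $\omega$. It is non-negative on $R_j$, because
$s^m\in\omega^jR_0$ for $s\in R_j$.
Fix a monomial valuation $\mu_i$ of $\MO_i$ with $\Q$-linearly independent weights.
Its residue field is $\kappa_i$. The formula in \ref{flags} defines its residue map $\res_i$,
and $\res_i\omega=\omega_i$.

Let $t=(t_1,\dots,t_{r_1})$ be the parameters of the first chart. For a non-zero form $s$ with
$\mu_1(s)=\mu_1(t^\gamma)$, its {\em initial form} is
$\ini(s):=\res_1(s/t^\gamma)t^\gamma$, of {\em degree} $\mu_1(s)$.
Let $\overline R_j\subset\MK^j_{\kappa_1}[t^{\pm1}]$ be the span of the initial forms of $R_j$.
All elements and ideals of these graded objects are understood to be homogeneous.
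Every element of $\kappa_1[t^{\pm1}]$ is a ratio of two elements of $\overline R_0$.
For a monomial valuation $\mu$ of the second chart, set
\begin{align*}
G(x)&:=\sup\{\mu(s)\mid s\in R_j,\ \ini(s)=x\}&&(x\in\overline R_j),\\
g(x)&:=\lim_kG(x^k)/k=\sup_kG(x^k)/k&&(x\in\overline R_0),
\end{align*}
with $G(0):=\infty$. We have $G(xy)\ge G(x)+G(y)$ and $G(x\omega_1)=G(x)$. For $x$ and $y$ of the same
degree, $G(x+y)\ge\min\{G(x),G(y)\}$.

\begin{lem}\label{cartier}
\begin{enumerate}
\item $G$ and $g$ are finite on non-zero elements, and the supremum defining $G$ is attained.
\item Let $\theta$ be a log form of $\kappa_1$. If $x\in\overline R_j$ and
$x\theta\in\overline R_{j+1}$, then $G(x\theta)\ge G(x)$. If moreover $j=0$, then $G(x\theta)\ge g(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $0\neq x\in\overline R_0$ as $\overline xt^\gamma$ with $\overline x\in\MO_1/(t)$.
If $z\in R_0$ and $\ini(z)=x^k$, the expansion of $z$ in the completion of $\MO_1$ shows that
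$\ord_{\MO_1}z\le k(|\gamma|+\ord\overline x)$.
Here $\ord$ denotes the order at the maximal ideal of a regular local ring.
By Izumi's theorem (\cite{Rees}, \cite{HS}), any two divisorial valuations centred at the maximal ideal
of an excellent normal local domain are bounded on it by constant multiples of each other.
We apply this to $\ord_{\MO_1}$ and $\ord_{\MO_2}$ on $\widetilde O$.
Since $\mu$ is bounded on $\MO_2$ by a multiple of $\ord_{\MO_2}$, we get $g(x)<\infty$.
For $x\in\overline R_j$, we have $mG(x)\le G(x^m/\omega_1^j)<\infty$.
Finally, $\mu$ takes only finitely many values on $R_j$ below any bound.

(2) We may assume $x\ne0$. Let $z$ and $y$ be lifts of $x$ and $x\theta$ that attain $G$.
The form $C(z^{p-1}y)=zC(y/z)$ lies in $R_{j+1}$. Its initial form is $x\theta$, because $C\theta=\theta$.
Hence $pG(x\theta)\ge(p-1)G(x)+G(x\theta)$.
Now let $j=0$ and $q=p^e$, and let $z'$ be a lift of $x^{q-1}$ that attains $G$.
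Then $C^e(z'y)=zC^e(z'y/z^q)\in R_1$ also has initial form $x\theta$.
Thus $G(x\theta)\ge G(x^{q-1})/q$, and we let $e\to\infty$.
\end{proof}

For a degree $\alpha$, set $\varphi(\alpha):=\sup\{\mu_2(z)\mid z\in R_0,\ \mu_1(z)=\alpha\}$.
The maximality of $v_1$ enters in the next proposition.

\begin{prop}\label{constant}
Let $\mu=\mu_2$. There is a non-zero ideal $J\subset\overline R_0$ such that every non-zero $x\in J$,
of degree $\alpha$, has the following properties.
\begin{enumerate}
\item[(a)] $G(x)=g(x)=\varphi(\alpha)$.
\item[(b)] The field $\kappa_1$ is generated by the ratios $x'/x$, where $x'\in\overline R_0$ has
degree $\alpha$ and $G(x')=\varphi(\alpha)$.
\item[(c)] $x\theta\in\overline R_1$ for some log form $\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
For $b=\theta^m/\omega_1\in\mathcal B(\omega_1)$, consider the non-zero ideal
$$I_b:=\{y\in\overline R_0\mid y\theta^j\in\overline R_j\text{ for }1\le j\le m\}.$$
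For any $\mu$, applying Lemma~\ref{cartier}(2) $m$ times gives
\begin{equation}\label{gain}
G(yb)\ge g(y)\qquad(y\in I_b).
\end{equation}
Choose a smooth $\Fp$-algebra $Q$ with fraction field $\kappa_1$ whose canonical module has a
generator $\eta_0$ with $\eta_0^m/\omega_1\in Q^\times$. Choose $0\ne c\in\overline R_0$ with
$Q[t^{\pm1}]\subset\overline R_0[1/c]$ and $\eta_0\in\overline R_1[1/c]$.
We claim that, for every $\mu$,
\begin{equation}\label{claim}
g(x')\le g(x_0)\quad\text{if }0\ne x_0\in c\overline R_0,\ \ 0\ne x'\in\overline R_0,\ \
\deg x'=\deg x_0.
\end{equation}
The claim is unchanged by scaling $\mu$. Changing the weights by factors in $[1-\epsilon,1+\epsilon]$
changes $g$ by a factor in the same interval. So in Steps 1--3 we may assume that the weights are integers.
Then $G$ has integer values.

\Step1 We construct a multiplicative function $w\ge g$ with $w(x_0)=g(x_0)$.
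Call a function $w\ge g$ on $\overline R_0$, with values in $[0,\infty]$, {\em admissible} if $w(1)=0$ and
\begin{gather*}
w(x+y)\ge\min\{w(x),w(y)\},\quad w(xy)\ge w(x)+w(y),\quad w(x^k)=kw(x),\\
w(yb)\ge\lceil w(y)\rceil\quad\text{for all }b\in\mathcal B(\omega_1)\text{ and }y\in I_b.
\end{gather*}
The function $g$ is admissible: the first inequality follows by taking $p^e$-th powers,
and the last one from (\ref{gain}). If $w$ is admissible and $w(x)<\infty$, set
$$w_x(y):=\lim_k\,\bigl(w(x^ky)-kw(x)\bigr).$$
The sequence is non-decreasing, so $w_x\ge w$. Also $w_x(xy)=w(x)+w_x(y)$.
We check that $w_x$ is admissible. Only the last condition is not immediate.
If $\lambda<w_x(y)$ and $\lambda\notin\Z$, then
$w_x(yb)\ge\lceil\lambda+kw(x)\rceil-kw(x)$ for large $k$.
Let $k\to\infty$ in such a way that $kw(x)\to0$ in $\mathbb R/\Z$. We get
$w_x(yb)\ge\lceil\lambda\rceil$, and we let $\lambda$ increase to $w_x(y)$.

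Consider the admissible $w$ with $w(x_0y)=g(x_0)+w(y)$ for all $y$. This set contains $g_{x_0}$.
It is closed under $w\mapsto w_x$ and under suprema of chains. By Zorn's lemma it has a maximal
element $w$. Then $w_x=w$ whenever $w(x)<\infty$. Hence $w(xy)=w(x)+w(y)$ for all $x$ and $y$.

\Step2 We show that $w$ is finite on non-zero elements.
Since $w(c)\le w(x_0)<\infty$, the function $w$ extends to $\overline R_0[1/c]$.
It suffices to show that the prime ideal $\mathfrak p:=\{h\in Q\mid w(h)=\infty\}$ is zero.
Otherwise, take a $p$-basis $f$ in $Q$ with $f_1\in\mathfrak p$ as in Lemma~\ref{coordinates},
and set $b:=\theta_f^m/\omega_1$. For large $l$, the element $y:=c^l(\prod f_i)^m$ lies in $I_b$.
We have $w(y)=\infty$, whereas $yb\in c^l(Q\setminus\mathfrak p)$. This contradicts admissibility.
Thus $w$ extends to $\kappa_1[t^{\pm1}]$, and it restricts to a real valuation of $\kappa_1$ over $O$.

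\Step3 We show that $w$ is trivial on $\kappa_1$. By admissibility,
$$w(b)\ge\lceil w(y)\rceil-w(y)\ge0\qquad(0\ne y\in I_b).$$
Suppose that $w(h)\notin\Z$ for some non-zero $h\in\overline R_0$. Replacing $y$ by a suitable $yh^k$,
we get $w(b)\ge1/3$ for every $b\in\mathcal B(\omega_1)$. This contradicts Proposition~\ref{approx}.
Hence $w$ has integer values. If $w|_{\kappa_1}$ were non-trivial, Lemma~\ref{discrete} would make it a
multiple of a divisorial valuation $u$ with $u(\omega_1)\le0$. This is impossible, as $v_1$ is maximal.
Therefore $g(x')\le w(x')=w(x_0)=g(x_0)$, which proves (\ref{claim}).

\Step4 Let $\mu=\mu_2$, fix $b$, and set $J_0:=cbI_b\subset c\overline R_0$.
A non-zero $x\in J_0$ is of the form $yb$ with $y\in cI_b$.
By (\ref{gain}) and (\ref{claim}), $G(x)\ge g(y)=g(x)\ge\varphi(\deg x)\ge G(x)$.
So (a) holds on $J_0$. Choose non-zero generators $h_1,\dots,h_l$ of the field $\kappa_1$ and a log form
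$\theta$. Take $J:=\{x\in J_0\mid xh_1,\dots,xh_l\in J_0,\ x\theta\in\overline R_1\}$.
\end{proof}

\begin{thm}\label{source}
In Notation~\ref{local}, there is an $O$-isomorphism $\kappa_1\simeq\kappa_2$ that takes $\omega_1$ to
$\omega_2$. In particular, all maximal lc flags over $O$ have the same length.
\end{thm}

\begin{proof}
Exchanging the two flags gives an ideal $J'$ and a function $\psi$ in place of $J$ and $\varphi$.

\Step1 Take a non-zero $x\in J$ of degree $\alpha$, and a lift $z\in R_0$ with
$\mu_2(z)=\beta:=\varphi(\alpha)$. Set
$$\mathcal D_j:=\{s\in R_j[1/z]\mid\mu_1(s)\ge0,\ \mu_2(s)\ge0\}.$$
By (a), $\varphi(k\alpha)=k\beta$ for $k\ge1$. Hence $\Ker\res_2\subset\Ker\res_1$ on the $O$-algebra
$\mathcal D_0$. By (b), $\res_1\mathcal D_0$ has fraction field $\kappa_1$.
Thus $\trdeg\kappa_2\ge\trdeg\kappa_1$. By symmetry equality holds, so $r_1=r_2=:r$.
A proper quotient domain of a domain of finite transcendence degree has smaller transcendence degree.
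Therefore the two kernels are equal, and we obtain an $O$-embedding $\kappa_1\to\kappa_2$.
The equality of the kernels also gives $\psi(k\beta)=k\alpha$.
In particular, $\varphi$ is injective on the set $\deg J$.

\Step2 We choose $x$ so that the embedding is surjective.
Using the weights of $\mu_2$, regard $\Sigma:=\mu_2(R_0\setminus0)$ as a subsemigroup of
$\Z_{\ge0}^r$. It generates $\Z^r$. Take $\Q$-linearly independent $\alpha_1,\dots,\alpha_r\in\deg J$.
The $N^r$ values $\varphi(\sum k_i\alpha_i)$, $1\le k_i\le N$, are distinct.
They are at most $(N+1)\varphi(\sum\alpha_i)$, because $\varphi$ is non-negative, superadditive and
homogeneous on $\deg J$. So they lie in a ball of radius $O(N)$ in $\Z^r$.
The boundary of the convex cone spanned by $\Sigma$ has $o(N^r)$ lattice points in that ball.
Hence we can choose $x$ so that $\beta$ lies in the interior of this cone.

For any $\beta'\in\deg J'$, some multiple $k\beta$ then lies in $\beta'+\Sigma\subset\deg J'$.
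Since $\psi(k\beta)=k\alpha$, property (b) for $J'$ shows that $\res_2\mathcal D_0$ has fraction field
$\kappa_2$. We identify $\kappa_1=\kappa_2=:\kappa$.

\Step3 We compare the forms. For $\eta\in\mathcal D_1$, we have $\eta^m/\omega\in\mathcal D_0$.
So the two residue maps have the same kernel on $\mathcal D_1$. They are non-zero on $\mathcal D_1$,
by (c) and Lemma~\ref{cartier}. Being $\mathcal D_0$-linear, they satisfy $\res_2=u\res_1$ on
$\mathcal D_1$ for some $u\in\kappa^\times$.

The module $\mathcal D_1$ is stable under $C$, and every element of $\MK^1_\kappa$ is the product of a
$p$-th power and an element of $\res_1\mathcal D_1$. Hence
$C(u\xi)=uC(\xi)=C(u^p\xi)$ for all $\xi\in\MK_\kappa^1$. This gives $u\in\Fp^\times$, and so $u^m=1$.
Take $\eta\in\mathcal D_1$ with non-zero residue. The two residues of $\eta^m/\omega$ agree, and therefore
$\omega_1=\omega_2$.
\end{proof}

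\begin{cor}\label{spring}
In Notation~\ref{local}, let $v$ be an lc flag over $O$, and let $N$ be the integral closure of the
image of $O$ in $\kappa(v)$.
\begin{enumerate}
\item Let $\mathfrak n$ be a maximal ideal of $N$, and $w$ a maximal lc flag of $\res_v\omega$ over
$N_{\mathfrak n}$. Then $v$ followed by $w$ is maximal over $O$.
\item If $v$ is maximal, the $O$-automorphisms of $\kappa(v)$ that fix $\res_v\omega$ act transitively on
the points of the geometric closed fibre of $\Spec N\to\Spec O$.
\end{enumerate}
\end{cor}

\begin{proof}
The ring $N$ is finite over $O$. For a local essentially \'etale $O$-algebra $O'$ dominating $O$, the scheme
$X_{O'}$ is normal and connected, so it again satisfies Notation~\ref{local}.
By \ref{etale} and Theorem~\ref{source}, maximal lc flags over $O$ and over $O'$ have the same length.

(1) Choose $O'$ so that $N\otimes_OO'$ has a local direct factor $N'$ lying over $\mathfrak n$.
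A factor of $\kappa(w)\otimes_NN'$ determines a lift of the composite flag.
As $N'$ is finite over $O'$, a valuation of this factor over $O'$ is also over $N'$,
hence over $N_{\mathfrak n}$. So the lift is maximal over $O'$.
The composite flag thus has the length of a maximal lc flag over $O$, and cannot be continued.

(2) Set $\kappa:=\kappa(v)$ and $\mathfrak p:=\Ker(O\to\kappa)$.
For every $O'$, the factors of $\kappa\otimes_OO'$ are $O'$-isomorphic by Theorem~\ref{source}.
So the subring $O'/\mathfrak pO'$ is a domain. Thus $O/\mathfrak p$ is geometrically unibranch, that is,
the geometric closed fibre of its normalization has one point.

The flag $v$ is also maximal over $O_{\mathfrak p}$. Let $E:=\Frac(O/\mathfrak p)$, and let $E'$ be the
separable closure of $E$ in $\kappa$. Apply Theorem~\ref{source} over a local essentially \'etale
$O_{\mathfrak p}$-algebra with residue field $E'$. Each factor of
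$\kappa\otimes_EE'=\kappa\otimes_{E'}(E'\otimes_EE')$ is then isomorphic to $\kappa$ over the
right-hand copy of $E'$, compatibly with the forms. In particular $E'$ is separably closed in each factor.
Hence $E'\otimes_EE'$ splits, and $E'/E$ is Galois.
The isomorphisms just obtained lift every element of $\operatorname{Gal}(E'/E)$ to an automorphism of
$\kappa$ fixing $\res_v\omega$. Since $\Frac N$ is purely inseparable over $E'$, this Galois group is
transitive on the geometric fibres of $\Spec N$ over the normalization of $O/\mathfrak p$.
\end{proof}

\section{Pluri-canonical representations of sources}

In this section we prove the finiteness result needed for gluing, Theorem~\ref{finite}.

\begin{nota}\label{global}
Let $S=\Spec P$ be of finite type over a function field. Let $(X,B)$ be an lc pair, possibly disconnected,
proper over $S$. Assume that $L:=\MO_X(m(K_X+B))$ is invertible and globally generated. Set
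$$A:=\bigoplus_{l\ge0}H^0(X,L^l),\qquad Y:=\Proj A.$$
An {\em lc flag of} $(X,B)$ is a flag $v$ over $P$, on the function field of a component of $X$,
that vanishes on a generator of $L$ at the centre of $v$. The residue defines a graded homomorphism
$$\rho_v:A\to\bigoplus_{l\ge0}\MK^{ml}_{\kappa(v)}.$$
Let $A_v$ be the integral closure of $\rho_v(A)$ in the target. It is graded and finite over $A$.
\end{nota}

\begin{thm}\label{finite}
Let $v$ be an lc flag of $(X,B)$. Every finitely generated group of $P$-automorphisms of $\kappa(v)$
that preserves $A_v$ acts on $A_v$ through a finite group.
\end{thm}

For a flag of length zero, this says that finitely generated groups of $B$-birational maps have finite
pluri-canonical representations.

\begin{proof}
Set $\kappa:=\kappa(v)$, and let $K\subset\kappa$ be the fraction field of the image of $P$.
The ring $A_v$ is generated in finitely many degrees. By Schur's theorem \cite[(9.9)]{Lam}, a finitely
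generated torsion linear group over any field is finite. So it suffices to show that each element
$\sigma$ of the group has finite order on the finite-dimensional space $V:=K\cdot(A_v)_l$.
This is clear for $l=0$, and also if $\kappa/K$ is finite.
Replacing $m$ by $ml$, we may assume that $l=1$ and $\trdeg_K\kappa>0$.
Suppose that $\sigma$ has infinite order on $V$.

\Step1 We transfer the spaces $R_{a,j}$ to $\kappa$. Let $M_{a,j}\subset\MK_\kappa^j$ be the $K$-span of
the residues of the $s\in R_{a,j}$ with $v(s)\ge0$. If $H$ is large enough, the following hold.
\begin{enumerate}
\item[(M1)] $1\in M_{a,0}$ and $M_{a,j}M_{a',j'}\subset M_{a+a',j+j'}$.
\item[(M2)] $C(M_{a,j}^{p-1}M_{a,j+1})\subset M_{a,j+1}$.
\item[(M3)] Given finitely many forms $\eta_i\in\MK_\kappa^{j_i}$ with $j_i\ge0$, there are $a$ and a
non-zero $z\in M_{a,0}$ with $z\eta_i\in M_{a,j_i}$ for all $i$.
\item[(M4)] There is a normal projective model $X'$ of $\kappa/K$ on which $V$ generates an invertible
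sheaf $L'\subset\MK_\kappa^m$. For some effective Cartier divisor $H'$, we have
$M_{a,ml}\subset H^0(X',L'^l(aH'))$ for all $a$ and $l$.
\item[(M5)] $L'$ is generated by forms in $V\cap M_{0,m}$ that are lc over $K$.
\end{enumerate}
Indeed, (M1) and (M2) follow from \ref{Raj}. Property (M3) holds once $M_{1,0}$ generates $\kappa$ and
$M_{1,1}\ne0$.

For (M4), take a normal model $X_1\to X$, projective over $S$, on which the first valuation of the flag
is a prime divisor $E$. We have $R_{a,ml}\subset H^0(X_1,L^l(aH_1))$ for some $H_1\ge0$.
For the sections $s$ with $v_E(s)\ge0$, we can remove $E$ from $H_1$, and then enlarge $H_1$ to a Cartier
divisor not containing $E$. Their residues are sections of the pull-back of $L^l(aH_1)$ to the
normalization of $E$. Repeat this along the flag, and take the fibre over $\Spec K$ at the end.
The pull-back $L'$ of $L$ is generated by $\rho_v(A_1)$, and $V\subset H^0(X',L')$ by integrality.
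This proves (M4). The non-zero elements of $\rho_v(A_1)$ are lc by Corollary~\ref{adjunction},
which proves (M5).

From now on we use only (M1)--(M5). Let $K'/K$ be finite and separable. We may replace $K$ by $K'$,
$\kappa$ by a factor of $\kappa\otimes_KK'$, $\sigma$ by a power preserving that factor, and
$V$ and $M_{a,j}$ by their $K'$-spans. Here (M2) persists because $K'=K'^pK$, and (M5) by \ref{etale}.
In particular, we may assume that $K$ is separably closed in $\kappa$.

\Step2 We find a point that is contracted by $\sigma$. After replacing $\sigma$ by a power and enlarging
$K$, the space $V$ has a basis $e_1,\dots,e_r$ with $\sigma e_j=\lambda_je_j$.
Some $\lambda_j$ is transcendental over $\Fp$. Complete it to a transcendence basis of $K$, and let $k_0$
be generated by the other members. Let $\Gamma$ be the regular projective curve over $k_0$ with function
field $K$, and let $0\in\Gamma$ be a zero of $\lambda_j$. Renumber so that
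$$\ord_0\lambda_1=\max_j\ord_0\lambda_j>0.$$

Consider the image of $(e_1:\dots:e_r):X'\to\mathbb P^{r-1}_K$, and take a $\overline K$-point $y'$ of it
with $y'_1=1$. Set $y_j:=y'_j$ if $\ord_0\lambda_j$ is maximal, and $y_j:=0$ otherwise.
Then $y$ also lies in the image. To see this, note that the ideal of the image is generated by homogeneous
eigenvectors $\Phi$ of $\sigma$. If the eigenvalue of $\Phi$ has order $(\deg\Phi)\ord_0\lambda_1$ at $0$,
then $\Phi(y)=\Phi(y')=0$. Otherwise every monomial of $\Phi$ vanishes at $y$.

Enlarge $K$ again, and replace $0$ by a point above it, so that the $y_j$ are purely inseparable over $K$.
By (M5), there is $\omega\in V\cap M_{0,m}$ that is lc over $K$ and does not vanish at $y$.
Let $U$ be the finite set given by Corollary~\ref{identity} for $\omega$.
Fix $a_0$ and a non-zero $c\in M_{a_0,0}$ with $cU\subset M_{a_0,0}$.

Fix a closed point $\infty\ne0$ of $\Gamma$. Choose a basis of $K$ over $K^p$ that is regular outside
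$\infty$, and let $\delta\in\Z_{\ge0}$ bound its pole orders at $\infty$.
Choose a normal projective model $\mathcal X\to\Gamma$ with generic fibre $X'$, on which
$e_1,\dots,e_r$ generate an invertible sheaf $\mathcal L$.
We identify divisors on $\Gamma$ with their pull-backs.
We have $\min_jv_E(e_j)=m$ for all but finitely many prime divisors $E\subset\mathcal X$.
So there is an effective divisor $D$ on $\Gamma$ such that, for every vertical $E$,
\begin{equation}\label{vertical}
\min_jv_E(e_j)\le
\begin{cases}m+\mult_ED&\text{if $E$ is not over $\infty$,}\\
\mult_ED&\text{if $E$ is over $\infty$.}\end{cases}
\end{equation}

\Step3 We define a height. Fix an integer $i>0$. Applying $\sigma^i$ to the local rings of $\mathcal X$
gives another model $\sigma^i\mathcal X\to\Gamma$ of $\kappa$. It satisfies (\ref{vertical}) with
$\sigma^ie_j$ in place of $e_j$, and with the same $D$.
For a real number $d\ge0$, let $M_{a,j}(d)$ consist of the $s\in M_{a,j}$ such that
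\begin{itemize}
\item $v_E(s)\ge j$ for the components $E$ of the fibre of $\sigma^i\mathcal X$ over $0$;
\item $v_E(s)\ge j$ for the components $E$ of the closed fibres of $\mathcal X$ over
$\Gamma\setminus\{0,\infty\}$;
\item $v_E(s)\ge-d\mult_E(\infty)$ for the components $E$ of the fibre of $\mathcal X$ over $\infty$.
\end{itemize}
For $z\in M_{a,j}$, let $\hgt(z)$ be the infimum of the $d$ such that $z$ lies in the $K$-span of
$M_{a,j}(d)$. Here the pair $(a,j)$ is regarded as part of the datum $z$.
The height is finite, because $\Gamma\setminus\infty$ is affine.
It is subadditive on products. The height of a $K$-linear combination is at most the largest height of
its terms. We claim that, for every log form $\theta$,
\begin{equation}\label{height}
\hgt(z\theta)\le\hgt(z)+\delta\qquad\text{if }z\in M_{a,j}\text{ and }z\theta\in M_{a,j+1}.
\end{equation}
Let $d>\hgt(z)$ and $d'>\hgt(z\theta)$. Since $z\theta=C(z^{p-1}\cdot z\theta)$, the form $z\theta$ is a
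$K$-linear combination of forms $C(xs_1\cdots s_{p-1}s')$. Here $x$ belongs to the chosen basis of
$K/K^p$, $s_l\in M_{a,j}(d)$ and $s'\in M_{a,j+1}(d')$.
These forms lie in $M_{a,j+1}(((p-1)d+d'+\delta)/p)$, by (M2) and because
$\lceil(pj+1)/p\rceil=j+1$. This proves (\ref{height}).

Fix $N>0$, and set $\xi:=c\omega^N\in M_{a_0,mN}$. By Corollary~\ref{identity}, we have
$1=\sum_{l=1}^{l_0}\Phi_l$, where $\Phi_l$ is a homogeneous polynomial of degree $l$ over $K$ in finitely
many elements $u\theta^{mN}/\omega^N$ with $u\in U$. Thus $\xi^l\Phi_l$ is a $K$-linear combination of
products of $l$ forms $cu\,\theta^{mN}$.
By (M3), choose a non-zero $z\in M_{a,0}$ whose product with any $j\le mNl_0$ of these log forms,
repetitions allowed, lies in $M_{a,j}$. Set $\gamma_1:=\max_{u\in U}\hgt(cu)$.
For $k\ge l_0$, we have $z\xi^k=\sum_lz\xi^{k-l}\cdot\xi^l\Phi_l$. Multiplying by the log forms one at a
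time and using (\ref{height}), we get
$$\hgt(z\xi^k)\le\max_{1\le l\le l_0}\bigl(\hgt(z\xi^{k-l})+l(\gamma_1+mN\delta)\bigr).$$
By induction on $k$,
\begin{equation}\label{growth}
\hgt(z\xi^k)\le k(\gamma_1+mN\delta)+O(1).
\end{equation}
Here and below, $O(1)$ is bounded as $k\to\infty$ for fixed $i$ and $N$.
The constants $\gamma_1,\gamma_2,\dots$ may depend on $i$, but not on $N$ or $k$.

\Step4 We derive a contradiction. Take a normal projective model $\mathcal Z\to\Gamma$ that dominates
$\mathcal X$ and $\sigma^i\mathcal X$. We may assume that it contains a horizontal prime divisor $E$ whose
generic point maps to $y$. Let $\mathcal M\subset\MK_\kappa^m$ be the invertible sheaf on $\mathcal Z$
generated by the $e_j$ over $\Gamma\setminus0$, and by the $\sigma^ie_j=\lambda_j^ie_j$ near the fibre over
$0$. By (M4) and (\ref{vertical}) there is an effective Cartier divisor $\mathcal H$ on $\mathcal Z$,
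depending on $i$, such that
\begin{equation}\label{sections}
M_{a,ml}(d)\subset H^0\bigl(\mathcal Z,\,l(\mathcal M+D)+a\mathcal H+d\infty\bigr)
\end{equation}
for all integers $a,l,d\ge0$. Indeed, one checks this along the prime divisors of the normal schemes
$\mathcal X$ (over $\Gamma\setminus0$) and $\sigma^i\mathcal X$ (over $\MO_{\Gamma,0}$), and pulls back.
On the generic fibre of $\sigma^i\mathcal X$, the poles are bounded by $a$ times the transform of $H'$,
because $\sigma^iV=V$.

Let $\ell$ be the class $E\cdot\mathcal A^{\dim\mathcal Z-2}$ for an ample divisor $\mathcal A$, rescaled so
that a divisor on $\Gamma$ has intersection number with $\ell$ equal to its degree.
Choose a Cartier divisor $E'$ such that $E-E'$ is effective and does not contain $E$.
If $W$ is an effective Cartier divisor, then $W-(\mult_EW)E'$ is effective and does not contain $E$.
Hence, for some $\gamma_2\ge0$,
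\begin{equation}\label{mult}
W\cdot\ell\ge-\gamma_2\mult_EW.
\end{equation}

The valuation $v_E$ is trivial on $K$. So by (\ref{growth}) there are an integer
$d\le k(\gamma_1+mN\delta)+O(1)$ and a form $s\in M_{a+ka_0,\,mkN}(d)$ with $v_E(s)\le v_E(z\xi^k)$.
The form $\omega$ generates $\mathcal M$ at the generic point of $E$, and $z\xi^k/\omega^{kN}=zc^k$.
Hence the divisor $W$ of $s$, as a section in (\ref{sections}), satisfies
$\mult_EW\le\gamma_3k+O(1)$. Now (\ref{mult}) gives
$$kN(\mathcal M+D+m\delta\infty)\cdot\ell\ge-\gamma_4k-O(1).$$
Letting first $k\to\infty$ and then $N\to\infty$, we obtain
$$\mathcal M\cdot\ell\ge-\deg(D+m\delta\infty).$$
The right-hand side does not depend on $i$.

On the other hand, choose $q=p^e$ with $y_j^q\in K$ for all $j$. Then $\mathcal M^q|_E$ is the pull-back of
the fractional ideal on $\Gamma$ generated by the $y_j^q$ outside $0$, and by the $\lambda_j^{iq}y_j^q$ at
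$0$. Since $\ord_0\lambda_j=\ord_0\lambda_1$ whenever $y_j\ne0$, we get
$$\mathcal M\cdot\ell=d_0-i\,(\ord_0\lambda_1)\deg(0),$$
with $d_0$ independent of $i$. This is a contradiction for large $i$.
\end{proof}

\section{Semi-ampleness for slc pairs}

In this section we prove the main theorems. We first work in Notation~\ref{global}, and construct
sections that are compatible with given gluing data.

\begin{dfn}
A {\em link} consists of two lc flags $v_1,v_2$ of $(X,B)$ and a $P$-isomorphism
$\kappa(v_1)\simeq\kappa(v_2)$ that takes $A_{v_1}$ onto $A_{v_2}$.
Writing $A'$ for this common ring, a link gives two finite graded homomorphisms
$\rho_{v_1},\rho_{v_2}:A\to A'$.
\end{dfn}

\begin{prop}\label{gluing}
The equivalence relation on $\Spec A$ generated by finitely many links is finite.
For some $l>0$, the sheaf $L^l$ is generated by the sections $s$ that satisfy
$\rho_{v_1}(s)=\rho_{v_2}(s)$ for each of these links.
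\end{prop}

\begin{proof}
Geometric points take values in a fixed algebraically closed field of infinite transcendence degree
over $\Fp$. Let $\mathcal R_1\subset\Spec A\times_S\Spec A$ be the union of the diagonal, the images of the
schemes $\Spec A'$, and their transposes. Its $l$-fold composite $\mathcal R_l$ is closed, and is finite over
both factors. Let $\mathcal C_l\subset\Spec A$ be the set of points over which $\mathcal R_l$ and
$\mathcal R_{l+1}$ have the same geometric points. These sets are constructible and increase with $l$.
The equivalence class of a geometric point is finite if and only if the point lies over some $\mathcal C_l$.

\Step1 We show that a class that lies over finitely many scheme points is finite.
If the class meets the vertex locus $\Spec A_0$, it is contained in a geometric fibre of the finite
morphism $\Spec A_0\to S$. So assume that it lies over a finite set $\Xi\subset Y$.

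For $y\in\Xi$, the scheme $X\times_Y\Spec\MO_{Y,y}$ satisfies Notation~\ref{local}, with any $\omega\in A_1$
that does not vanish at $y$. Choose a maximal lc flag $v_y$ over $\MO_{Y,y}$, and set $A_y:=A_{v_y}$.
Inverting the homogeneous elements of $A$ that do not vanish at $y$ turns $A\to A_y$ into
$\MO_{Y,y}[\omega^{\pm1}]\to N[\omega^{\pm1}]$, with $N$ as in Corollary~\ref{spring}.
Thus every geometric point of $\Spec A$ over $y$ lifts to $\Spec A_y$.
By Corollary~\ref{spring}(2), the automorphisms of $\kappa(v_y)$ that fix $\rho_{v_y}(A)$ permute these lifts
transitively. They act on $A_y$ through a finite group, and we choose finitely many representatives.

Next, take a link and a point $e\in\Proj A'$ whose two images $y_1,y_2$ lie in $\Xi$.
There are finitely many such $e$. Let $\omega_i\in A_1$ be non-zero at $y_i$.
The forms $\rho_{v_i}(\omega_i)$ differ by a unit of $\MO_{\Proj A',e}$, so they have the same lc flags over
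this ring. Let $w$ be a maximal one.
By Corollary~\ref{spring}(1), $v_i$ followed by $w$ is maximal over $\MO_{Y,y_i}$.
Theorem~\ref{source} now gives isomorphisms
$$\kappa(v_{y_1})\simeq\kappa(w)\simeq\kappa(v_{y_2}).$$
They identify both $A_{y_i}$ with the integral closure of $\res_w(A')$, and they identify
$\rho_{v_{y_i}}$ with $\res_w\circ\rho_{v_i}$.
Every geometric point of $\Spec A'$ over $e$ lifts to the spectrum of this integral closure.

The chosen automorphisms and these isomorphisms generate a groupoid with finitely many objects and finitely
many generators. Its automorphism groups are finitely generated. By Theorem~\ref{finite}, it has finite orbits
on the geometric points of $\coprod_{y\in\Xi}\Spec A_y$.
By construction, any lifts of two points of our class that are related by $\mathcal R_1$ lie in the same
orbit. Hence the class is finite.

\Step2 We show that every class is finite. Let $\Sigma$ be the set of scheme points under a class.
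It lies in one fibre of $\Spec A\to S$, and we take closures in that fibre.
Let $\Sigma'$ be the finite set of generic points of the components of maximal dimension of
$\overline\Sigma$. Suppose that a point $\tau\in\mathcal R_1$ has first projection $\zeta\in\Sigma'$.
The map $\overline{\{\tau\}}\to\overline{\{\zeta\}}$ is finite and surjective, so the points over $\Sigma$ are
dense in $\overline{\{\tau\}}$. Their second projections lie in $\Sigma$.
Thus the second projection of $\overline{\{\tau\}}$ lies in $\overline\Sigma$, and it has the same dimension
as $\overline{\{\zeta\}}$. This shows that $\Sigma'$ is stable under the relation.

By Step 1, a point $\zeta\in\Sigma'$ lies in some $\mathcal C_l$. Then $\mathcal C_l$ contains a dense open
subset of $\overline{\{\zeta\}}$, so it meets $\Sigma$. Hence our class is finite.

\Step3 The sets $\mathcal C_l$ cover $\Spec A$. By quasi-compactness of the constructible topology, one of them
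is the whole space. So the equivalence relation equals some $\mathcal R_l$, and it is finite.
By \cite[Theorem~6]{KollarQ}, a finite set-theoretic equivalence relation on a scheme essentially of finite type
over a noetherian $\Fp$-scheme has a geometric quotient, and the quotient map is finite and surjective.
Our quotient is affine by Chevalley's theorem \cite[III.4.1]{Knutson}.
Its coordinate ring maps into the graded subring
$$A^{\rm inv}:=\{s\in A\mid\rho_{v_1}(s)=\rho_{v_2}(s)\text{ for each link}\}.$$
Thus $A$ is finite over $A^{\rm inv}$. Therefore the homogeneous elements of positive degree of $A^{\rm inv}$
have no common zero on $X$.
\end{proof}

\begin{lem}\label{frobenius}
Let $\nu:\overline X\to X$ be the normalization of a reduced scheme, and let $M$ be an invertible sheaf on $X$.
Assume that $s\in H^0(\overline X,\nu^*M)$ takes the same value at any two geometric points with the same image
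in $X$. Then $s^{p^e}$ descends to $X$ for all large $e$.
\end{lem}

\begin{proof}
Trivialize $M$ locally. The finite morphism $\Spec\MO_X[s]\to X$ is bijective on geometric points, so it is a
universal homeomorphism. Hence a power of Frobenius factors through it, and $s^{p^e}\in\MO_X$.
\end{proof}

\begin{nasi}[Reduction to function fields]\label{reduction}
In Theorems~\ref{main} and~\ref{boundary}, we may assume that $S$ is affine. All the data are defined over a
function field $k_1\subset k$. We take $k_1$ so large that the normalizations, the conductors and their
components are also defined over it. Normality, the condition $S_2$ and the nodes then descend by faithful
flatness.

Log canonicity descends as well. Indeed, if $W$ is a normal birational model over $k_1$, then $W_k$ is integral.
The pull-back of $K_W$ to its normalization $W'$ is $K_{W'}$ plus an effective conductor divisor.
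So a crepant coefficient greater than one on $W$ gives such a coefficient on $W'$.
Finally, semi-ampleness is unaffected by field extension. Thus we may assume that $k$ is a function field.
\end{nasi}

In both theorems, only the descent from the normalization needs proof.

\begin{proof}[Proof of Theorem~\ref{main}]
Write $\nu^*(K_X+\Delta)=K_{\overline X}+B$. Choose an even $m$ such that $M:=\MO_X(m(K_X+\Delta))$ is
invertible and $L:=\nu^*M$ is globally generated. We use Notation~\ref{global} for $(\overline X,B)$.

Consider the components of the conductor on $\overline X$ that lie over nodes with two geometric branches.
(This omits only the inseparable nodes in characteristic two.)
Let $D$ be the normalization of their union, and let $\tau$ be the involution of $D$ over $X$ that exchanges the
branches. A local generator of the dualizing sheaf at such a node has simple poles and opposite residues on the
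two branches. Hence the residue embeds $M|_D$ in the sheaf of rational $m$-canonical forms on $D$,
equivariantly for $\tau$.

Each component $D_1$ of $D$ defines an lc flag $v$ of length one, with
$A_v=\bigoplus_lH^0(D_1,M^l|_{D_1})$. Indeed, this ring is integrally closed in the target of $\rho_v$, and it
is finite over $A$ because $L$ is globally generated. So $\tau$ defines finitely many links.
By Proposition~\ref{gluing}, some $L^l$ is generated by sections $s$ such that $s|_D$ is $\tau$-invariant.

Let $x$ be a geometric point of $X$. The points of $\nu^{-1}(x)$ correspond to the irreducible components of
the strict henselization $\Spec\MO^{\rm sh}_{X,x}$. This local scheme is $S_2$, so it is connected in
codimension one \cite{Hartshorne}. If two of its components meet in codimension one, they form the two branches
of a node there. Specializing these branches, we find a geometric point $d$ of $D$ over $x$ such that $d$ and
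$\tau(d)$ map to the two corresponding points of $\nu^{-1}(x)$.
Hence each of our sections $s$ is constant on $\nu^{-1}(x)$.
By Lemma~\ref{frobenius}, $M^{lp^e}$ is globally generated for large $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{boundary}]
Let $\overline Z$ be the normalization of $Z$, and let $B_{\overline Z}$ be the different.
Then $(\overline Z,B_{\overline Z})$ is an lc pair, and for sufficiently divisible $m$ the residue identifies
the pull-back of $M:=\MO_X(m(K_X+B))$ with $L:=\MO_{\overline Z}(m(K_{\overline Z}+B_{\overline Z}))$
\cite[Section~4.1]{Kollar}. We may assume that $L$ is globally generated, and we use Notation~\ref{global} for
$(\overline Z,B_{\overline Z})$.

Let $(z_1,z_2)$ be a geometric point of $\overline Z\times_Z\overline Z$, lying over $x\in X$.
Let $Z_i$ be the component of $\overline Z$ containing $z_i$, and choose a maximal lc flag $w_i$ over the local
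ring of $Z_i$ at $z_i$. We apply Section~2 with $O=\MO_{X,x}$ and the identity morphism of $\Spec O$.
By Corollary~\ref{spring}(1), $v_{Z_i}$ followed by $w_i$ is maximal over $O$.
By Theorem~\ref{source}, there is an $O$-isomorphism $\kappa(w_1)\simeq\kappa(w_2)=:\kappa$ that is compatible
with the residues of $M$.

Let $W$ be the normalization in $\kappa$ of the common centre on $X$ of these flags.
It is finite over $Z$, and the flags $w_i$ give two $Z$-morphisms $\pi_1,\pi_2:W\to\overline Z$.
Each $z_i$ lifts along $\pi_i$. By Corollary~\ref{spring}(2), we can choose the isomorphism so that the two
lifts coincide. Then $(\pi_1,\pi_2)(W)$ is a closed subset of $\overline Z\times_Z\overline Z$ containing
$(z_1,z_2)$. Moreover $\rho_{w_i}=\pi_i^*$, and both rings $A_{w_i}$ equal $\bigoplus_lH^0(W,M^l|_W)$.
So we have constructed a link.

Apply this to geometric generic points of the components of $\overline Z\times_Z\overline Z$.
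We get finitely many links for which the sets $(\pi_1,\pi_2)(W)$ cover $\overline Z\times_Z\overline Z$.
Proposition~\ref{gluing} and Lemma~\ref{frobenius} show that $M|_Z$ is semi-ample.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{abundance}]
The normalization of $X$ in (1), and of $\lfloor B\rfloor$ in (2), is a disjoint union of projective lc $n$-folds
with nef log canonical divisors. These divisors are semi-ample by hypothesis.
Apply Theorem~\ref{main} and Theorem~\ref{boundary}, respectively.
\end{proof}

\section{Appendix: Valuations and log forms}

In this section we prove the facts on valuations used above.
Throughout, $F$ is a function field of transcendence degree $n$, $O\subset F$ is a subring essentially of finite
type over $\Fp$, and $0\ne\omega\in\MK^m_F$.

\begin{lem}\label{chart}
Let $O$ be local, and let $v$ be a flag of length $r$ over $O$. There is a regular local ring $\MO$ with fraction
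field $F$, essentially of finite type over $\Fp$ and dominating $O$, with part of a regular system of parameters
$t=(t_1,\dots,t_r)$, such that the following hold.
\begin{enumerate}
\item The centre of $v$ on $\MO$ is $(t)$, with residue field $\kappa(v)$, and the $v(t_i)$ form a basis of
$\Z^r$.
\item We have $\omega=ut^\gamma\theta_f^m$ with $u\in\MO_{(t)}^\times$ and $\gamma\in\Z^r$, where $f$ consists of
$t$ and of lifts to $\MO_{(t)}$ of a $p$-basis of $\kappa(v)$.
\end{enumerate}
\end{lem}

We call $\MO$ a {\em chart}. Its {\em monomial valuations} are those of $\MO_{(t)}$ given by positive real weights
on $t_1,\dots,t_r$. Their graded rings are $\kappa(v)[t]$, so $f$ is orthogonal for all of them.
If $v(\omega)=0$, then $\gamma=0$, and they all vanish on $\omega$.

\begin{proof}
If $v$ does not dominate $O$, follow it by a divisorial valuation of $\kappa(v)$ that dominates the image of $O$.
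In either case we get a flag $v'$ dominating $O$, of length $d\in\{r,r+1\}$.
It is an Abhyankar valuation over a perfect field, so \cite[Theorem~1.1]{KK} applies.
That theorem gives a model of $F$ on which $v'$ is centred at a smooth point with $d$-dimensional local ring
$\MO$. Moreover, each member of a prescribed finite set of non-zero elements of $\MO_{v'}$ is a unit times a
monomial in a regular system of parameters $t_1,\dots,t_d$ of $\MO$.

We prescribe the following elements, inverted where necessary: generators of an algebra of which $O$ is a
localization, lifts of uniformizers for the steps of $v'$, lifts of generators of $\kappa(v)$, a $p$-basis $f^0$
for $v$ as in \ref{flags}, and $\omega/\theta_{f^0}^m$.
Then $\MO$ dominates $O$, and the $v'(t_i)$ form a basis of $\Z^d$.
If $d=r+1$, the last uniformizer has $v$-value zero. So some $t_i$, say $t_d$, has $v$-value zero.
The centre of $v$ contains $(t_1,\dots,t_r)$ and has residue field $\kappa(v)$, so it has height $r$.
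This proves (1).

Take $f=(t_1,\dots,t_r,f^0_{r+1},\dots,f^0_n)$. Each $f^0_i$ is a unit of $\MO_{(t)}$ times a Laurent monomial in
$t$, so $\theta_{f^0}/\theta_f\in\MO_{(t)}$. This ratio has $v$-value zero, so it is a unit. This proves (2).
\end{proof}

\begin{cor}\label{adjunction}
If $\omega$ is lc over $O$ and $v$ is an lc flag over $O$, then $\res_v\omega$ is lc over $O$.
\end{cor}

\begin{proof}
Otherwise $v$ can be continued to a flag $v'$ over $O$ with $v'(\omega)<0$. Localize $O$ at the centre of $v'$
and take a chart. Some $\gamma_i$ is negative, and $\gamma_i$ is the value of $\omega$ at the divisor $t_i=0$.
This is a contradiction.
\end{proof}

\begin{lem}\label{coordinates}
Let $Q$ be a regular domain essentially of finite type over $\Fp$ with fraction field $F$, and let
$\mathfrak p\ne0$ be a prime ideal. There are $f_1\in\mathfrak p$ and $f_2,\dots,f_n\in Q$ such that
$df_1\wedge\dots\wedge df_n$ generates $\Omega^n_Q$ at $\mathfrak p$.
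\end{lem}

\begin{proof}
Take regular parameters of $Q_{\mathfrak p}$ and lifts of a $p$-basis of its residue field, which is separable
over $\Fp$. All of them can be chosen in $Q$.
\end{proof}

\begin{lem}\label{almost}
Let $v$ be a real valuation, $f$ a $p$-basis and $\epsilon\ge0$. Assume that
$v(\theta/\theta_f)\ge-\epsilon$ for every log form $\theta$. For $q=p^e$, write $h=\sum h_J^qf^J$ with
$J\in\{0,\dots,q-1\}^n$. Then
$$v(h_J^qf^J)\ge v(h)-n(q-1)\epsilon.$$
\end{lem}

\begin{proof}
Replacing $f_i$ by $h$ multiplies $\theta_f$ by $D_ih/h$. Hence $v(D_ih)\ge v(h)-\epsilon$.
For $q=p$, the map $h\mapsto h_J^pf^J$ is the operator $\prod_i(1-(D_i-J_i)^{p-1})$, which has degree $n(p-1)$
in the $D_i$. This proves the case $e=1$. Iterating it, the total loss is at most
$n(p-1)\epsilon(1+p+\dots+p^{e-1})$.
\end{proof}

\begin{lem}\label{discrete}
Let $w$ be a valuation with value group $\Z$ that is bounded below on $\mathcal B(\omega)$.
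Then $w$ is divisorial, and $w(\omega)=-\min_{b\in\mathcal B(\omega)}w(b)$.
\end{lem}

\begin{proof}
Choose $f$ such that $w(\theta_f^m/\omega)$ is minimal. By Lemma~\ref{almost} with $\epsilon=0$, the $p$-basis $f$
is orthogonal, which gives the formula. The initial forms of the $p^n$ monomials $f^J$ are then linearly
independent over the $p$-th powers in the graded ring $\kappa[\pi^{\pm1}]$, where $\kappa$ is the residue field
and $\pi$ is a uniformizer. So $[\kappa:\kappa^p]\ge p^{n-1}$, and hence $\trdeg\kappa\ge n-1$.
\end{proof}

The next proposition extends the lc condition from divisorial valuations to all real valuations.

\begin{prop}\label{approx}
If $\omega$ is lc over $O$, then every real valuation $v$ over $O$ satisfies
$\inf_{b\in\mathcal B(\omega)}v(b)\le0$.
\end{prop}

\begin{proof}
Suppose that the infimum $\delta$ is positive. After scaling, we may assume that $v(x)=1$ for some $x\in F$.
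Choose $\epsilon>0$ and a rational number $\rho$ with $np\epsilon<\rho<\delta/(2mn)$.
Choose $f$ such that $b_f:=\theta_f^m/\omega$ satisfies $v(b_f)<\delta+m\epsilon$.
Then Lemma~\ref{almost} applies to $v$ and $f$.

\Step1 We estimate Taylor expansions. The field $F$ is separable algebraic over $\Fp(f)$. So there is a unique
homomorphism $\tau:F\to F[[T_1,\dots,T_n]]$ with $\tau(f_i)=f_i(1+T_i)$ and $\tau(h)\equiv h\bmod(T)$.
For $I\ne0$, take $q=p^e$ with $|I|<q\le p|I|$. The coefficient $\tau_I(h)$ of $T^I$ in $\tau(h)$ is
$\sum_J\binom JIh_J^qf^J$. Hence
\begin{equation}\label{taylor}
v(\tau_I(h))\ge v(h)-np\epsilon|I|.
\end{equation}
For any real valuation $u$ of $F$, set $u_\rho(\sum a_IT^I):=\inf_I(u(a_I)+\rho|I|)$.

\Step2 Fix $h\in F^\times$. We claim that
\begin{equation}\label{disc}
u_\rho(\tau(h)-h)>u(h)
\end{equation}
for every $u$ that is sufficiently close to $v$ on a suitable finite subset of $F^\times$.

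Take a polynomial $\Phi$ over $\Fp$ with $\Phi(f,h)=0$ whose derivative $h'$ in the last variable at $(f,h)$ is
non-zero. Let $y$ be the truncation of $\tau(h)$ in degrees at most $l$, and write
$$\Phi(f_1(1+T_1),\dots,f_n(1+T_n),\,y+Z)=\sum_k\Phi_kZ^k,\qquad\Phi_k\in F[T].$$
By (\ref{taylor}), $y\to\tau(h)$ with respect to $v_\rho$ as $l\to\infty$.
So $\Phi_0\to0$ and $\Phi_1\to\tau(h')$, and all the $v_\rho(\Phi_k)$ are bounded below.
Choose first a large real number $\lambda$, and then a large $l$. Then the inequalities
\begin{gather*}
\lambda>u(h),\qquad u_\rho(y-h)>u(h),\qquad u_\rho(\Phi_1-h')>u(h'),\\
u_\rho(\Phi_k)+(k-1)\lambda>u(h')\qquad(k\ne1)
\end{gather*}
hold for $u=v$. They are strict and involve only finitely many elements of $F$, so they hold for $u$ close to $v$.
For such $u$, the map
$$Z\mapsto Z-h'^{-1}\sum_k\Phi_kZ^k$$
preserves the $T$-adically closed set $\{Z\in(T)F[[T]]\mid u_\rho(Z)\ge\lambda\}$.
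It is a $T$-adic contraction of $(T)F[[T]]$, with fixed point $\tau(h)-y$.
So $u_\rho(\tau(h)-y)\ge\lambda$, and (\ref{disc}) follows.

\Step3 We approximate $v$ by a discrete valuation over $O$. Given finitely many $h\in F^\times$ and $N>0$, set
$a_h:=\lfloor Nv(h)\rfloor$. Adjoin to $O$ the elements $x$, $h^Nx^{-a_h}$ and $x^{a_h+1}h^{-N}$, together with
generators of $F$ lying in $\MO_v$, and normalize. We get a noetherian normal subring of $\MO_v$ in which $x$ is
not a unit. A height one prime containing $x$ gives a discrete valuation $u$ over $O$. If we scale it so that
$u(x)=1$, it has rational values, and $|u(h)-v(h)|\le1/N$.

Let $h_1,\dots,h_s\in F^\times$ generate $F$. We include among them $b_f$ and generators of an algebra $O_0$ of
which $O$ is a localization. By Step 2, we can choose $u$ so that (\ref{disc}) holds for all the $h_j$, and so
that $u(b_f)>\delta/2$.

\Step4 We construct a divisorial valuation that violates the lc condition. On the ring of power series with
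$u_\rho>-\infty$, the function $u_\rho$ has values in a discrete group. The infimum defining it is therefore
attained, and initial forms multiply. So it is a valuation.
Thus $w:=u_\rho\circ\tau$ is a discrete valuation on $\Fp[h_1,\dots,h_s]$, and it extends to $F$.

By (\ref{disc}), $w(b_f)=u(b_f)$, and $u_\rho(\tau(h)-h)>0$ for all $h\in O_0$.
So $w$ is non-negative on $O_0$, with the same centre as $u$. Hence $w$ is over $O$.
The identity $\tau(D_ih)=(1+T_i)\,\partial\tau(h)/\partial T_i$ gives $w(D_ih/h)\ge-\rho$, first for
$h\in\Fp[h_1,\dots,h_s]$ and then for quotients of such elements.
For any $p$-basis $f'$, we have $\theta_{f'}/\theta_f=\det(D_if'_j/f'_j)$. Therefore
$$w(b)\ge w(b_f)-mn\rho>0\qquad\text{for all }b\in\mathcal B(\omega).$$
By Lemma~\ref{discrete}, a multiple of $w$ is a divisorial valuation over $O$ that is negative on $\omega$.
This is a contradiction.
\end{proof}

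\begin{cor}\label{identity}
Assume that $\omega$ is lc over a subfield $K\subset F$. There is a finite set $U\subset F^\times$ with the
following property. For every $N>0$, the element $1$ is a polynomial over $K$, without constant term, in the
elements $ub^N$ with $u\in U$ and $b\in\mathcal B(\omega)$.
\end{cor}

\begin{proof}
Choose $U$ containing $1$ such that $Q:=K[U]$ is regular with fraction field $F$, and such that $\omega$ generates
$(\Omega_Q^n)^{\otimes m}$. If the assertion fails, the elements $ub^N$ generate a proper ideal of the
$K$-algebra that they generate. So there is a valuation of $F$, trivial on $K$, that is positive on all of them.
It is non-trivial and has finite rank. Its coarsening $v$ of rank one satisfies $v(ub^N)\ge0$ for all $u$ and $b$.

If $v(u)<0$ for some $u\in U$, then $\inf_bv(b)>0$, contrary to Proposition~\ref{approx}.
Otherwise $v$ has a non-zero centre $\mathfrak p$ on $Q$. For $f$ as in Lemma~\ref{coordinates}, we get
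$v(\theta_f^m/\omega)=-m\sum_iv(f_i)<0$. Since $1\in U$, this is again a contradiction.
\end{proof}

\begin{thebibliography}{BWX}

\bibitem[BWX]{BWX} F.~Bernasconi, J.~Witaszek, Z.~Xu,
{\em Abundance for threefolds in positive characteristic}, arXiv:2610.10439.

\bibitem[BX]{BX} H.~Blum, C.~Xu,
{\em Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. {\bf 190} (2019).

\bibitem[C]{Canton} E.~Canton,
{\em Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[DS]{DS} R.~Datta, K.~E.~Smith,
{\em Frobenius and valuation rings}, Algebra Number Theory {\bf 10} (2016); correction, {\bf 11} (2017).

\bibitem[F]{Fujino} O.~Fujino,
{\em Abundance theorem for semi log canonical threefolds}, Duke Math. J. {\bf 102} (2000), 513--532.

\bibitem[FG]{FG} O.~Fujino, Y.~Gongyo,
{\em Log pluricanonical representations and the abundance conjecture}, Compos. Math. {\bf 150} (2014), 593--620.

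\bibitem[HX]{HX} C.~D.~Hacon, C.~Xu,
{\em On finiteness of B-representations and semi-log canonical abundance},
Adv. Stud. Pure Math. {\bf 70} (2016), 361--377.

\bibitem[H]{Hartshorne} R.~Hartshorne,
{\em Complete intersections and connectedness}, Amer. J. Math. {\bf 84} (1962).

\bibitem[HS]{HS} R.~H\"ubl, I.~Swanson,
{\em Discrete valuations centered on local domains}, J. Pure Appl. Algebra {\bf 161} (2001).

\bibitem[KK]{KK} H.~Knaf, F.-V.~Kuhlmann,
{\em Abhyankar places admit local uniformization in any characteristic},
Ann. Sci. \'Ecole Norm. Sup. {\bf 38} (2005).

\bibitem[Kn]{Knutson} D.~Knutson,
{\em Algebraic spaces}, Lecture Notes in Math. {\bf 203}, Springer, 1971.

\bibitem[Ko1]{KollarQ} J.~Koll\'ar,
{\em Quotients by finite equivalence relations}, in: Current developments in algebraic geometry,
MSRI Publ. {\bf 59}, 2012.

\bibitem[Ko2]{Kollar} J.~Koll\'ar,
{\em Singularities of the minimal model program}, Cambridge Tracts in Math. {\bf 200}, 2013.

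\bibitem[L]{Lam} T.~Y.~Lam,
{\em A first course in noncommutative rings}, Graduate Texts in Math. {\bf 131}, Springer.

\bibitem[O]{OAI} OpenAI,
{\em Log abundance in numerical dimension one for threefolds in positive characteristic},
preprint, October 5, 2026, github.com/openai/math.

\bibitem[Pat]{Patakfalvi} Zs.~Patakfalvi,
{\em Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014).

\bibitem[Pau]{Paun} M.~P\u aun,
{\em Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. {\bf 76} (2007).

\bibitem[Po1]{Posva1} Q.~Posva,
{\em Abundance for slc surfaces over arbitrary fields}, arXiv:2110.10543.

\bibitem[Po2]{Posva2} Q.~Posva,
{\em Gluing theory for slc surfaces and threefolds in positive characteristic}, arXiv:2110.09387.

\bibitem[Q]{Qin} S.~Qin,
{\em Abundance for semi log canonical threefolds in positive characteristic}, arXiv:2611.35857.

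\bibitem[R]{Rees} D.~Rees,
{\em Izumi's theorem}, in: Commutative algebra, MSRI Publ. {\bf 15}, 1989.

\bibitem[Ta]{Tanaka} H.~Tanaka,
{\em Abundance theorem for semi log canonical surfaces in positive characteristic}, arXiv:1301.6889.

\bibitem[Te]{Temkin} M.~Temkin,
{\em Metrization of differential pluriforms on Berkovich analytic spaces},
in: Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem[X]{Xu} Z.~Xu,
{\em Abundance for threefolds in positive characteristic when $\nu=2$}, arXiv:2307.03938.

\end{thebibliography}

\end{document}
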